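\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\sgn}{\mathrm{sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\title{Hodge types in the cohomology of $\M_{g,n}$\\ beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Hodge type $(a,b)$ with $a\neq b$ can occur in $H^k(\M_{g,n})$ only if $k\geq g+|a-b|/3$, and we give the corresponding bound for every symplectic local system. In particular $H^p(\Mb_{g,n},\Omega^q(\log\partial))=0$ when $p>q$ and $p+2q<3g/2$. We deduce a bound on the generators of the cohomology of $\Mb_{g,n}$.
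\end{abstract}

\section{Introduction}

Throughout, $\M_{g,n}\subset\Mb_{g,n}$ are the moduli stacks of smooth and of stable complex curves of genus $g$ with $n$ markings, and $\partial$ is the boundary divisor.

Arbarello and Cornalba \cite{AC} showed that $H^2(\Mb_{g,n})$ is tautological. Polito \cite{Po} did the same for $H^4$ when $g\geq 8$, and Canning, Larson and Payne \cite{CLP} removed the hypothesis on $g$. The general problem is to find how far up in degree the cohomology stays tautological. Tautological classes have Hodge type $(a,a)$, so the first obstruction is a type $(a,b)$ with $a\neq b$. Such types have been studied one degree at a time, up to degree $15$ in \cite{BFP,CLP,BIKL}, and up to degree $18$ for holomorphic forms in \cite{CLPW}. In arbitrary degree, the stability theorems \cite{Ha1,Lo,Bo,MW} exclude them from $H^k(\M_{g,n})$ when $3k\leq 2g-2$.

We prove that if a type $(a,b)$ with $a\neq b$ occurs in the mixed Hodge structure $H^k(\M_{g,n})$, then
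\[
k\geq g+\frac{|a-b|}{3}\qquad\text{and}\qquad k+\min(a,b)\geq\frac{3g}{2}.
\]
So the range of degrees grows from $2g/3$ to $g$ next to the diagonal of the Hodge diamond, and to $3g/2$ on its edges. Between these two degrees, the part of the cohomology which is not of Tate type has Hodge coniveau at least $3g/2-k$. The precise statements are Theorem \ref{main}, which allows symplectic coefficients, Corollary \ref{cor}, and Theorem \ref{gen}, on the generators of $H^*(\Mb_{g,n})$.

We do not prove that the classes of type $(a,a)$ in this range are tautological. In particular we do not settle the conjecture of \cite{CLP,Pa} that $H^k(\Mb_{g,n})$ is tautological for even $k\leq 20$. Nor do we expect our bound to be sharp; see Conjecture \ref{conj}.

The starting point of the proof is that of \cite{AC}: by a vanishing theorem of Harer \cite{Ha2}, classes of low degree are detected on the boundary. We split the boundary in two. The strata of reducible curves are controlled by Harer's theorem. The strata of irreducible curves correspond to the cut systems of \cite{Ha1}, and we control them by a local study of their links, in the spirit of Harder's work on the boundary cohomology of arithmetic groups. A single linear function of the degree, the Hodge type and the local system keeps track of both steps. Stability is used only once, with no range.

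Other results which go past the usual stable range are the secondary stability of Galatius, Kupers and Randal-Williams \cite{GKR}, the uniform twisted stability of \cite{MPPR}, and Gaifullin's finiteness theorem for the Torelli group in degrees at most $g-2$ \cite{Ga}. We do not use them.

\section{Stable graphs and local systems}

Cohomology has rational coefficients. The exact and spectral sequences below come from the standard functors on mixed Hodge modules \cite{Sa}, so they respect mixed Hodge structures. We write $\M_1$ for $\M_{1,1}$.

Let $V$ be the local system on $\M_{g,d}$ with fibre $H^1(C)$. For a partition $\lambda$ with $|\lambda|$ boxes and $\ell(\lambda)\leq g$ rows, let $V_\lambda\subset S_\lambda(V)\subset V^{\otimes|\lambda|}$ be the irreducible symplectic local system of highest weight $\lambda$. Here $S_\lambda$ is the Schur functor. The system $V_\lambda$ is pure of weight $|\lambda|$.

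\begin{definition}
A {\bf type} of a graded mixed Hodge structure $H^*$ is a triple $(j,a,b)$ such that $h^{a,b}(H^j)\neq 0$. It is {\bf diagonal} if $a=b$.
\end{definition}

Put $k=j+|\lambda|$. The groups $H^j(\M_{g,d},V_\lambda)$ and $H^j_c(\M_{g,d},V_\lambda)$ are summands of $H^k$ and $H^k_c$ of the $|\lambda|$-th fibre power of the universal curve. Their types therefore satisfy $a,b\geq 0$, with $a+b\geq k$ in the first case and $a+b\leq k$ in the second.

We use four known facts.
\begin{enumerate}
\item[(A)] For $g\geq 1$ and any local system $W$, we have $H^j_c(\M_{g,d},W)=0$ if $j<2g-2+\max(d,1)$ \cite{Ha2}.
\item[(B)] For fixed $j$ and large $g$, the group $H^j(\M_g)$ is spanned by monomials in the $\kappa$ classes \cite{Ha1,MW}. So its types are diagonal.
\item[(C)] If $(j,a,b)$ is a type of $H^*(\M_1,V_{(n)})$ with $a>b$, then it is $(1,n+1,0)$ and $n\geq 10$ (Eichler--Shimura).
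\item[(D)] There is no nonzero holomorphic $k$-form on $\Mb_{g,n}$ for $0<k\leq 10$, nor for $k=11$ if $g\geq 2$ \cite[Theorem 1.1]{CLPW}.
\end{enumerate}

Let $\Gamma$ be a stable graph with $e$ edges and first Betti number $h$. Let $\M_\Gamma=\prod_v\M_{g_v,d_v}$, let $\xi_\Gamma\colon\M_\Gamma\to\Mb_{g,d}$ be the gluing map, and let $\iota\colon\M_{g,d}\to\Mb_{g,d}$ be the inclusion. With $\lambda$ understood, put
\[
\cL_\Gamma=\xi_\Gamma^*R\iota_*V_\lambda .
\]
The limit of $V$ along the stratum has weight graded object
\begin{equation}\label{limit}
\Q^h\oplus\bigoplus_vV_v\oplus\Q(-1)^h ,
\end{equation}
where $V_v$ is the system $V$ of the vertex $v$. The cohomology sheaves of $\cL_\Gamma$ are computed by the Koszul complex of the logarithms of the $e$ Dehn twists. Its term of degree $t$ is the limit of $V_\lambda$ tensored with $\Lambda^t(\Q(-1)^e)$.

\section{The size of a type}

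\begin{definition}
The {\bf size} of a type, for the coefficient system $V_\lambda$, is
\[
\eps=\eps_\lambda(j,a,b)=9j-5a-b+6|\lambda|-3\ell(\lambda).
\]
\end{definition}

Raising the degree by one raises the size by $9$. We shall meet several complexes which, like $\cL_\Gamma$, are attached to $V_\lambda$ and live on a product of smaller moduli spaces.

\begin{definition}
A {\bf piece} of degree $t$ of such a complex $\cL$ is a summand $\boxtimes_vV_{\nu_v}(-r)$ of $\gr^W\cH^t(\cL)$. Its {\bf gain} is
\[
\gamma=3t-2r+2\Big(|\lambda|-\sum_v|\nu_v|\Big)-\Big(\ell(\lambda)-\sum_v\ell(\nu_v)\Big).
\]
\end{definition}

In all our cases $\gr^W\cH^t(\cL)$ is a sum of pieces. By the K\"unneth formula, every type of the hypercohomology of $\cL$ is then {\bf assembled} from a piece and from types $(j_v,a_v,b_v)$ with coefficients in $V_{\nu_v}$. This means that it equals $(t+\sum j_v,\,r+\sum a_v,\,r+\sum b_v)$. If $\eps_v$ is the size of the type at $v$, the assembled type has size
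\begin{equation}\label{add}
\eps=\sum_v\eps_v+3\gamma .
\end{equation}
When a piece is obtained in several steps, the gains of the steps add up.

We estimate gains with two rules from representation theory.
\begin{enumerate}
\item[(R1)] If $\bigotimes_iS_{\kappa_i}(U_i)$ occurs in $S_\lambda(\bigoplus_iU_i)$, then $\kappa_i\subset\lambda$, $\sum|\kappa_i|=|\lambda|$ and $\ell(\lambda)\leq\sum\ell(\kappa_i)$.
\item[(R2)] If $V_\nu(-s)$ occurs in $S_\kappa(V)$, then $\nu\subset\kappa$ and $|\kappa|=|\nu|+2s$. Hence $\ell(\kappa)\leq\ell(\nu)+2s$.
\end{enumerate}
The first follows from the Littlewood--Richardson rule. The second holds because the $\nu$-isotypic part of a tensor power of $V$ is obtained from the traceless tensors of shape $\nu$ by inserting copies of the symplectic form.

\section{Pull-back to the boundary}

Let $U_c\subset\Mb_{g,d}$ be the open set of curves with at most $c$ irreducible components. Put
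\[
K^*_{g,d}(\lambda)=H^*(U_1,\iota_!V_\lambda).
\]
This is the cohomology of the locus of irreducible curves relative to the nodal ones. We compare it first with $H_c^*(\M_{g,d},V_\lambda)$, and then with $H^*(\M_g,V_\lambda)$.

\begin{proposition}\label{red}
Every type of $K^*_{g,d}(\lambda)$ is a type of $H^*_c(\M_{g,d},V_\lambda)$, or has the form $(j+e-1,a,b)$, where:
\begin{itemize}
\item $e$ is the number of edges of a stable graph $\Gamma$ with at least two vertices;
\item $(j,a,b)$ is assembled from a piece of $\cL_\Gamma$ and from types of the groups $K^*_{g_v,d_v}(\nu_v)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Z_c=U_c\setminus U_{c-1}$. With coefficients in $\iota_!V_\lambda$ we have exact sequences
\[
H^j(U_c)\to H^j(U_{c-1})\to H^{j+1}_{Z_c}(U_c).
\]
For large $c$, the first term is the compactly supported cohomology of $\M_{g,d}$.

The locus $Z_c$ is the disjoint union of the quotients $[U_\Gamma/\mathrm{Aut}\,\Gamma]$. Here $\Gamma$ runs over the graphs with $c$ vertices and no loops, and $U_\Gamma$ is the product over the vertices of the loci of irreducible curves. Locally $Z_c$ is cut out by the $e$ parameters which smooth the edges of $\Gamma$.

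For the origin $i$ of a disc, $i^!\iota_!=i^*R\iota_*[-1]$. Applying this to each of the $e$ parameters, we find that the local cohomology along $U_\Gamma$ is the cohomology of the extension by zero of $\cL_\Gamma[-e]$ from $\M_\Gamma$ to $U_\Gamma$. The quotient by $\mathrm{Aut}\,\Gamma$ selects a direct summand. Now filter $\cL_\Gamma$ by its pieces.
\end{proof}

\begin{lemma}\label{torus}
Every piece of $\cL_\Gamma$ has gain at least $-h$. If $\lambda=\emptyset$, the gain is at least $0$.
\end{lemma}

\begin{proof}
By (\ref{limit}), a piece of degree $t$ lies in some
\[
\Lambda^t(\Q(-1)^e)\otimes S_\alpha(\Q^h)\otimes S_\beta(\Q(-1)^h)\otimes\boxtimes_vV_{\nu_v}(-s).
\]
Thus $r=t+|\beta|+s$ and $|\lambda|-\sum|\nu_v|=|\alpha|+|\beta|+2s$. By (R1) and (R2), $\ell(\lambda)-\sum\ell(\nu_v)\leq\ell(\alpha)+\ell(\beta)+2s$. Hence
\[
\gamma\geq t+2|\alpha|-\ell(\alpha)-\ell(\beta)\geq-\ell(\beta).
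\]
Finally $\ell(\beta)\leq h$, and $\beta=\emptyset$ if $\lambda=\emptyset$.
\end{proof}

Now let $g\geq 2$ and $d=0$. Let $\Gamma_m$ be the graph with one vertex and $m$ loops, and write $\cL_m=\cL_{\Gamma_m}$. The group $\mathrm{Aut}\,\Gamma_m$ permutes the loops and flips each of them. Let $\sgn$ be the sign of the permutation of the loops. As a superscript, it denotes the corresponding isotypic part.

\begin{proposition}\label{irr}
There is a spectral sequence
\[
E_1^{m,j}=H^j(\M_{g-m,2m},\cL_m)^{\sgn}\ \Longrightarrow\ K^{m+j}_{g,0}(\lambda),
\]
with $0\leq m\leq g$ and $E_1^{0,j}=H^j(\M_g,V_\lambda)$.
\end{proposition}

\begin{proof}
The boundary of $U_1$ is a normal crossing divisor whose strata correspond to the graphs $\Gamma_m$. Resolve $\iota_!\Q$ by the orientation sheaves of the normalized closed strata, and tensor with $R\iota_*V_\lambda$. By the local product structure, the restriction of $R\iota_*V_\lambda$ to a normalized closed stratum is the derived direct image of its restriction to the open stratum.
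\end{proof}

\section{Gains for irreducible curves}\label{gains}

For $m=g$ all the types of $E_1^{m,*}$ are diagonal, since $H^*(\M_{0,2g})$ and (\ref{limit}) are of Tate type. For $1\leq m<g$, let $\cF_m$ be the derived direct image of $\cL_m$ on $\M_{g-m}$. If $g-m\geq 2$, the fibre over a curve $C$ is the configuration space $\Conf_{2m}(C)$. In that case $\mathrm{Aut}\,\Gamma_m$ acts along the fibres, and $E_1^{m,*}=H^*(\M_{g-m},\cF_m^{\sgn})$. If $g-m=1$, the fibre is the quotient of $\Conf_{2m}(C)$ by translations.

The pieces of $\cF_m$ arise in two stages.

\medskip
{\it The nodes.} Write (\ref{limit}) as $V'\oplus H_1\oplus\dots\oplus H_m$, where $V'$ has fibre $H^1(C)$ and $H_l=\Q\oplus\Q(-1)$. The logarithm $N_l$ of the $l$-th twist acts on $H_l$. For one node, the graded limit of $V_\lambda$ is a sum of terms $V'_\mu\otimes\Sym^pH(-s)$. By (R1) and (R2),
\[
\mu\subset\lambda,\qquad|\lambda|-|\mu|=p+2s,\qquad\ell(\lambda)-\ell(\mu)\leq 2s+\min(p,1).
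\]
Each term gives two pieces of $\cL_1$:
\begin{equation}\label{table}
\begin{array}{l|c|c|c|c}
&\text{degree}&\text{piece}&\text{weight}&\text{gain at least}\\ \hline
\ker N&0&V'_\mu(-s)&|\lambda|-p&2p-\min(p,1)\\
\mathrm{coker}\,N&1&V'_\mu(-s-p-1)&|\lambda|+p+2&1-\min(p,1)
\end{array}
\end{equation}
For $m$ nodes we repeat this step $m$ times. No step has negative gain.

\medskip
{\it The configuration space.} We then tensor with $\gr^WH^i$ of the fibre. By \cite{To}, this is a subquotient of a sum of products of three kinds of factors:
\begin{itemize}
\item $\Q(-1)$ in degree $1$, which has gain $1$;
\item $\Q(-1)$ in degree $2$, which has gain $4$;
\item $V'$ in degree $1$, which adds a box to $\mu$, or removes one and twists by $(-1)$. The gain is $1$ if a box is added to an existing row, and at least $2$ otherwise.
\end{itemize}
We say that the resulting pieces come from $H^i$ of the fibre. We have shown the following.

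\begin{lemma}\label{crude}
A piece of $\cF_m$ which comes from $H^i$ of the fibre has gain at least $i$. If $\lambda=\emptyset$, a piece of degree $t$ has gain at least $t$.
\end{lemma}

For small $m$ we need more, and we get it from the differentials. In the rest of this section $g-m\geq 2$. The classes of the diagonals are linearly independent, so $H^1(\Conf_{2m}(C))=H^1(C^{2m})$ is pure of weight $1$. Also $H^2(\Conf_2(C))=H^2(C^2)/\Q[\Delta]$ is pure of weight $2$.

Let $x,y\in C$ be the two branches of a node. The first cohomology of the nodal curve is the extension of $H^1(C)$ by $\Q$ given by the Abel--Jacobi class of $x-y$. Hence moving $x$ along $u\in H_1(C)$ acts on the graded limit by an operator $X_u\in\mathfrak{sp}(V'\oplus H)$ which lowers weights by one, and moving $y$ acts by $-X_u$. The $X_u$ and $N$ span the Heisenberg algebra $\mathfrak n$, with centre $\Q N$, which is the nilradical of the stabilizer of the line $\Q\subset H$. When we filter $\cH^t(\cL_m)$ by weight, the first differential in its cohomology along the fibre is the cup product with this monodromy class.

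By highest weight theory, the invariants $V_\lambda^{\mathfrak n}$ are the term of the first row of (\ref{table}) with
\begin{equation}\label{inv}
\mu=(\lambda_2,\lambda_3,\dots),\qquad p=\lambda_1,\qquad s=0 .
\end{equation}

\subsection{One node}

\begin{lemma}\label{weights}
The sheaf $\cH^1(\cF_1)$ has weights at most $|\lambda|+1$, and $\cH^2(\cF_1)$ has weights at most $|\lambda|+3$.
\end{lemma}

\begin{proof}
It is enough to check the stalks at a general curve $C$ of genus $g-1$. Let $M'$ be the moduli space of genus $g$ curves with level $3$ structure. Let $Y$ be the normalization in $M'$ of the Satake compactification of $\M_g$, and let $\jmath\colon M'\to Y$ be the inclusion.

The stable curves over the point $[C]$ of the Satake compactification are those obtained by gluing two points of $C$, together with their limits as the two points collide. By proper base change and transfer, the stalk of $\cH^t(\cF_1)$ at $C$ embeds in $(R^t\jmath_*V_\lambda)_z$, where $z\in Y$ lies over $[C]$.

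Near $z$ the complement of $M'$ has two strata. The stratum $S_1$ lies over $\M_{g-1}\times\M_{1,1}$ and has codimension $2$. The stratum $S_0$ lies over $\M_{g-1}$, contains $z$, and has codimension $3$. Write $\jmath=\jmath_0\jmath_1$, where $\jmath_1$ adds $S_1$ and $\jmath_0$ adds $S_0$. The unshifted intersection complex is
\[
IC=\tau_{\leq 2}R\jmath_{0*}\tau_{\leq 1}R\jmath_{1*}V_\lambda .
\]
So $(R^1\jmath_*V_\lambda)_z=\cH^1(IC)_z$, and there is an exact sequence
\[
\cH^2(IC)_z\to(R^2\jmath_*V_\lambda)_z\to(\jmath_{0*}R^2\jmath_{1*}V_\lambda)_z .
\]
By purity \cite{BBD,Sa}, $\cH^t(IC)_z$ has weights at most $|\lambda|+t$.

The system $V_\lambda$ extends across $S_1$. The link of $S_1$ is a circle bundle of nonzero degree over a curve, so its $H^2$ is pure of weight $3$. Thus $R^2\jmath_{1*}V_\lambda$ is pure of weight $|\lambda|+3$, and its local invariants have weights at most $|\lambda|+3$.
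\end{proof}

\begin{proposition}\label{one}
Every piece of $\cF_1^{\sgn}$ has gain at least $2$, except the piece $\Q$ in degree $0$ when $\lambda=\emptyset$.
\end{proposition}

\begin{proof}
Here $\cF_1^{\sgn}$ is the part invariant under the flip $x\leftrightarrow y$. The flip acts trivially on $V'$ and by $-1$ on $H$. By Lemma \ref{crude}, we only have to consider $H^0$ and $H^1$ of the fibre, with coefficients in $\ker N$ or $\mathrm{coker}\,N$.

\smallskip
{\it $H^0$ of $\mathrm{coker}\,N$.} These pieces have degree $1$ and weight at least $|\lambda|+2$. By Lemma \ref{weights} none survives.

\smallskip
{\it $H^1$ of $\mathrm{coker}\,N$.} These have degree $2$ and weight $|\lambda|+p+3$. Lemma \ref{weights} forces $p=0$, and then the gain is at least $1+1$.

\smallskip
{\it $H^0$ of $\ker N$.} This is (\ref{inv}), on which the flip acts by $(-1)^{\lambda_1}$. If $\lambda\neq\emptyset$ we must have $p=\lambda_1\geq 2$, and the gain is at least $3$.

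\smallskip
{\it $H^1$ of $\ker N$.} Suppose that a piece $V'_\nu(-r)$ has gain less than $2$. Then $p=0$, and $\nu$ is obtained by adding a box to an existing row of $\mu$. In particular $\mu$ and $\lambda$ are not empty.

Let $M_0$ be the sum of the terms with $p=0$. A flip-invariant element of $H^1(C^2)\otimes M_0$ has the form $T_x+T_y$, for a linear map $T\colon H_1(C)\to M_0$. Our piece contains such a $T\neq 0$ which is a highest weight vector for $\Sp(V')$ and is killed by the first differential. The component of that differential in $\Sym^2V'\subset H^2(\Conf_2(C))$ gives
\begin{equation}\label{cocycle}
X_uT(w)+X_wT(u)=0\qquad\text{for all }u,w .
\end{equation}
The expression $X_{u'}X_uT(w)$ is symmetric in $u',u$, because $NT=0$. It is skew in $u,w$ by (\ref{cocycle}). Hence it vanishes, and $X_uT(w)\in V_\lambda^{\mathfrak n}$.

If some $X_uT(w)$ is nonzero, it is an invariant with $p=1$. Otherwise the values of $T$ are invariants with $p=0$. In both cases (\ref{inv}) gives $\lambda_1\leq 1$. So $\mu$ is a single column, and the box is added to its first row.

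Then $V'_\nu$ is the Cartan product of $V'$ and $V'_\mu$. Its highest weight vector has the form $T(w)=f(w)\,m_0$, with $f$ a linear form and $m_0\in M_0$. Equation (\ref{cocycle}) gives $f(u)X_um_0=0$ for all $u$, so $m_0$ is invariant under $\mathfrak n$. By (\ref{inv}), $\lambda=\emptyset$, a contradiction.
\end{proof}

\subsection{Two nodes}

\begin{lemma}\label{nokernel}
Let $M$ be an algebraic representation of $\Sp(V'\oplus H)$, with $\dim V'\geq 4$. A vector of $M/NM$ with $p\geq 1$ which is killed by all the $X_u$ is zero.
\end{lemma}

\begin{proof}
We may take $M=V_\lambda$, in the situation of one node. Since $H^1(\Conf_2(C))$ is pure of weight $1$, the common kernel of the $X_u$ is $\gr^WH^0(\Conf_2(C),\cH^1(\cL_1))$. A nonzero vector as in the statement would give a class there of weight at least $|\lambda|+3$.

The only differential on this class lands in $H^2(\Conf_2(C),\cH^0(\cL_1))$, which has weights at most $|\lambda|+2$. So the class survives in $\cH^1(\cF_1)$, against Lemma \ref{weights}.
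\end{proof}

\begin{proposition}\label{two}
Every piece of $\cF_2^{\sgn}$ has gain at least $1$.
\end{proposition}

\begin{proof}
A piece of gain $0$ comes from $H^0$ of the fibre. So its vectors are killed by the operators $X_u$ of both nodes. By (\ref{table}), at each node we are either in $\mathrm{coker}\,N$ with $p\geq 1$, or in $\ker N$ with $p=0$.

Lemma \ref{nokernel} rules out the first case. In the second, (\ref{inv}) shows that the vectors are fixed by $\Sp(V'\oplus H_l)$. These two groups generate the whole symplectic group. Hence $\lambda=\emptyset$ and the piece is $\Q$ in degree $0$. The exchange of the nodes acts trivially on it, so it does not lie in $\cF_2^{\sgn}$.
\end{proof}

\subsection{Trivial coefficients}

\begin{proposition}\label{trivial}
If $\lambda=\emptyset$ and $m\geq 2$, every piece of $\cF_m^{\sgn}$ has positive degree and gain at least $2$.
\end{proposition}

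\begin{proof}
Degree $0$ is excluded by the sign, and degrees $t\geq 2$ are covered by Lemma \ref{crude}. The stalk of $\cF_m$ is the cohomology of a torus bundle over $\Conf_{2m}(C)$. Up to sign, its Chern classes are the sums of the canonical classes at the two branches of each node. These are linearly independent modulo the diagonals. So $\cH^1(\cF_m)$ is a sum of copies of $V'$, each of gain $2$.
\end{proof}

\section{Hodge types of the open moduli space}

\begin{theorem}\label{main}
Let $g\geq 1$, and let $(j,a,b)$ be a type of $H^*(\M_g,V_\lambda)$ with $a>b$. Then
\[
9j-5a-b+6|\lambda|-3\ell(\lambda)\geq 6g-1 .
\]
\end{theorem}

We first bound the size of all types, diagonal or not, in compactly supported cohomology and in the groups $K$. The Theorem then follows from Proposition \ref{irr}, by induction on the degree.

\begin{lemma}\label{compact}
Every type of $H^*_c(\M_{g,d},V_\lambda)$ has size at least $6g$. If $\lambda=\emptyset$ and $g\geq 1$, the size is at least $6g+2$.
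\end{lemma}

\begin{proof}
Write $n=|\lambda|$, $\ell=\ell(\lambda)$, $k=j+n$ and $u=k-a\geq 0$. Since $a+b\leq k$,
\[
\eps\geq 4j+4u+n-3\ell .
\]
This settles $g=0$, where $\lambda=\emptyset$. For $g\geq 1$, fact (A) gives $j=2g-1+w$ with $w\geq 0$, and
\[
\eps-6g\geq 2(g-\ell)+(n-\ell)+4(u+w-1).
\]
Both claims follow, unless $u=w=0$ and one of the following holds:
\begin{itemize}
\item $\ell\geq g-1$ and $n\leq g+3$;
\item $\lambda=\emptyset$ and $g\leq 2$.
\end{itemize}
We show that these cases do not occur.

As $j=2g-1$, fact (A) gives $d\leq 1$, and by the Leray sequence our group is $H^j_c(\M_g,V_\lambda)$. A nonzero class of type $(k,0)$ in $H^k_c$ of a smooth stack defines a nonzero holomorphic $k$-form on a smooth compactification. Here $0<k\leq 3g+2$. So (D) gives $g\geq 4$, and we are in the first case.

The form gives a nonzero section of $\Omega^j_{\M_g}\otimes F^nV_\lambda$ killed by the Gauss--Manin connection. Evaluate it at a general curve $C$, and put $E=H^0(K_C)$ and $Q=H^0(2K_C)$. We get a nonzero element of $\Lambda^jQ\otimes S_\lambda(E)\subset\Lambda^jQ\otimes E^{\otimes n}$ killed by the Kodaira--Spencer map. It is killed in each tensor factor separately, since the $n$ outputs lie in different summands.

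Antisymmetrize in $\ell$ suitable factors and contract the others with covectors. This gives a nonzero $A\in\Lambda^jQ\otimes\Lambda^\ell E$ with
\[
\sum_i(\omega\omega_i)\wedge\partial_iA=0\qquad\text{for all }\omega\in E,
\]
where $\omega_i$ is a basis of $E$ and $\partial_i$ are the dual contractions.

Fix $\omega\neq 0$ and a complement of $\omega E$ in $Q$. Up to signs, the operator above is the raising operator of $\mathfrak{sl}_2$ on $\Lambda^*(\omega E)\otimes\Lambda^*E\cong\Lambda^*(E\otimes\mathbb C^2)$. Its kernel has only nonnegative weights. So every term of $A$ has at least $\ell\geq g-1$ factors in $\omega E$, and $A\wedge\Lambda^2(\omega E)=0$.

The representation $\Lambda^2\Sym^2E$ of $\mathrm{GL}(E)$ is irreducible, and $\Sym^2E\to Q$ is onto by Max Noether's theorem. Hence the spaces $\Lambda^2(\omega E)$ span $\Lambda^2Q$, and $A\wedge\Lambda^2Q=0$. This forces $2g-1=j\geq 3g-4$, against $g\geq 4$.
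\end{proof}

\begin{proposition}\label{K}
Every type of $K^*_{g,d}(\lambda)$ has size at least $6g$. If $\lambda=\emptyset$ and $g\geq 1$, the size is at least $6g+2$.
\end{proposition}

\begin{proof}
We use induction on $3g-3+d$. By Proposition \ref{red} and Lemma \ref{compact}, we may suppose that the type comes from a graph with at least two vertices. Then $e-1\geq h$ and $\sum g_v=g-h$. By (\ref{add}) and Lemma \ref{torus},
\[
\eps=9(e-1)+\sum_v\eps_v+3\gamma\geq 9h+6(g-h)-3h=6g .
\]
If $\lambda=\emptyset$, then $\gamma\geq 0$, which improves the bound by $3h$. If moreover $h=0$ and $g\geq 1$, some vertex has positive genus, and it improves the bound by $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $g=1$, fact (C) gives the stronger bound
\begin{equation}\label{eleven}
\eps=9-5(n+1)+6n-3=n+1\geq 11 .
\end{equation}
For $g\geq 2$ we argue by induction on $(j,|\lambda|)$ in lexicographic order, for all genera at once. Let $\eps$ be the size of $(j,a,b)$.

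\medskip
{\it First case: $\lambda\neq\emptyset$.} The type occurs in the term $E_1^{0,j}$ of Proposition \ref{irr}. If it occurs in the abutment, Proposition \ref{K} applies. Otherwise $(j+1-m,a,b)$ is a type of $E_1^{m,*}$ for some $m\geq 1$, and $m<g$ because $a\neq b$.

That type is assembled from a piece $V'_\nu(-r)$ of $\cF_m$, of degree $t$ and gain $\gamma$, and from a type $(j',a-r,b-r)$ of $H^*(\M_{g-m},V'_\nu)$, of size $\eps'$. By (\ref{add}),
\[
\eps=9(m-1)+\eps'+3\gamma .
\]
If $g-m=1$, then (\ref{eleven}) and Lemma \ref{crude} give $\eps\geq 9g-7\geq 6g-1$.

Let $g-m\geq 2$, so that the piece lies in $\cF_m^{\sgn}$. We have $j'=j+1-m-t<j$, unless $m=1$ and $t=0$. In that case $j'=j$, and $|\nu|<|\lambda|$ by (\ref{inv}). So by induction $\eps'\geq 6(g-m)-1$, and
\[
\eps\geq 6g-1+3(m+\gamma-3).
\]
Finally $m+\gamma\geq 3$. This is Proposition \ref{one} for $m=1$, Proposition \ref{two} for $m=2$, and Lemma \ref{crude} for $m\geq 3$.

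\medskip
{\it Second case: $\lambda=\emptyset$.} Here the exceptional piece of Proposition \ref{one} blocks the descent, so we go up in genus. By (B) there is a largest $G\geq g$ such that $(j,a,b)$ is a type of $H^*(\M_G)$. It is enough to prove that $\eps\geq 6G-1$. We use Proposition \ref{irr} in genus $G+1$.

The group $H^j(\M_G)$ is the bottom term in the spectral sequence computing $E_1^{1,j}=H^j(\M_G,\cF_1^{\sgn})$. Suppose that our type is killed there. Then $(j-1,a,b)$ is assembled from a piece of positive degree and from a type of degree less than $j$ on $\M_G$. By induction $\eps-9\geq 6G-1$, and we are done.

So we may assume that the type occurs in $E_1^{1,j}$. It does not occur in $E_1^{0,j}=H^j(\M_{G+1})$, by the choice of $G$. Two possibilities remain.

The first is that $(j+1,a,b)$ is a type of $K^*_{G+1,0}(\emptyset)$. Then Proposition \ref{K} gives $\eps+9\geq 6(G+1)+2$, as required.

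The second is that $(j+2-m,a,b)$ is a type of $E_1^{m,*}$ with $2\leq m\leq G$. With the notation of the first case,
\[
\eps=9(m-2)+\eps'+3\gamma .
\]
If $m=G$, then (\ref{eleven}) gives $\eps\geq 9G-7\geq 6G-1$. If $m<G$, Proposition \ref{trivial} gives $t\geq 1$ and $\gamma\geq 2$. Then $j'=j+2-m-t<j$, and by induction
\[
\eps\geq 9(m-2)+6(G+1-m)-1+6=6G-1+3(m-2).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor}
If $(k,a,b)$ is a type of $H^*(\M_{g,n})$ with $a\neq b$, then
\[
k\geq g+\frac{|a-b|}{3}\qquad\text{and}\qquad k+\min(a,b)\geq\frac{3g}{2}.
\]
In particular $H^p(\Mb_{g,n},\Omega^q(\log\partial))=0$ when $p>q$ and $p+2q<3g/2$.
\end{corollary}

\begin{proof}
We may take $a>b$ and $g\geq 1$. As in Section \ref{gains}, the pieces of the direct image of $\Q$ under $\M_{g,n}\to\M_g$ have nonnegative gain. So (\ref{add}) and Theorem \ref{main} give $9k-5a-b\geq 6g-1$.

Since $a+b\geq k$, the left side is at most $6k-2(a-b)$, and at most $4k+4b$. Both numbers are even, so both are at least $6g$.

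Lastly, $H^p(\Mb_{g,n},\Omega^q(\log\partial))=\gr_F^qH^{p+q}(\M_{g,n},\mathbb C)$. Its types are of the form $(p+q,q,b)$ with $b\geq p$. For $p>q$ they are not diagonal, and the second inequality applies.
\end{proof}

\section{A conjecture on higher degrees}

The proof of Proposition \ref{one} suggests where Theorem \ref{main} loses ground.

\begin{conjecture}\label{conj}
For $j<2g-2$, all the types of $H^j(\M_g,V_\lambda)$ are diagonal, and its part of weight $j+|\lambda|$ is tautological.
\end{conjecture}

What follows is motivation, not proof. By (A), a class in this range must be detected on the boundary. Passing through one node raises the genus by one, and raises the degree by the degree of the piece. Pieces of degree at least $2$ are therefore compatible with the conjecture.

The pieces of degree $1$ are few. One of them leads from $\nu=(1^{n+1})$ to $\lambda=(1^n)$. Another leads from $\nu=\emptyset$ to $\lambda=(1^3)$, and corresponds to the Johnson homomorphism. Both have gain exactly $2$. The second, followed three times by the first, raises both the genus and the degree by $4$. This is why our bound has slope $1$ along the diagonal. Our argument only counts Hodge numbers, so it cannot see that such a composition vanishes, as we expect it to do on non-diagonal classes.

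The bound $2g-2$ cannot be raised. Van Zelm \cite{vZ} showed that the bielliptic locus has a non-tautological class in $H^{22}(\M_{12})$.

\section{Generators of the cohomology of $\Mb_{g,n}$}

\begin{theorem}\label{gen}
Let $g\geq 2$, $a\neq b$ and $k=a+b$. If
\[
g+\frac n2>k-\frac{|a-b|}{3},
\]
then $H^{a,b}(\Mb_{g,n})$ is spanned by push-forwards from the boundary, by pull-backs from $\Mb_{g,n-1}$, and by products of such pull-backs with $\psi$ classes. If $g>k-|a-b|/3$, the push-forwards from the boundary suffice.
\end{theorem}

In odd degree $k$ this applies to the whole cohomology group. Thus $H^k(\Mb_{g,n})$ comes from the boundary as soon as $g\geq k$. The corresponding bound in \cite[Theorem 1.3]{CLP} is $g\geq 3k/2+1$.

\begin{proof}
The quotient of $H^k(\Mb_{g,n})$ by the push-forwards from the boundary is $W_kH^k(\M_{g,n})$. So the last claim, and the case $n=0$, follow from Corollary \ref{cor}.

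Let $n\geq 1$. By \cite[Lemma 3.1]{CLP}, the quotient of $W_kH^k(\M_{g,n})$ by the pull-backs and their products with $\psi$ classes is a sum of copies of the groups $W_kH^{k-n}(\M_g,V_\lambda)$ with $|\lambda|=n$. If $(a,b)$ occurs in one of them, Theorem \ref{main} gives
\[
6k-2|a-b|-3n-3\ell(\lambda)\geq 6g-1 .
\]
Since $\ell(\lambda)\geq 1$, this contradicts the hypothesis.
\end{proof}

\begin{thebibliography}{MPPR}

\bibitem[AC]{AC} E. Arbarello, M. Cornalba, {\it Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88 (1998).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BFP]{BFP} J. Bergstr\"om, C. Faber, S. Payne, {\it Polynomial point counts and odd cohomology vanishing on moduli spaces of stable curves}, Ann. of Math. 199 (2024).

\bibitem[Bo]{Bo} S. Boldsen, {\it Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012).

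\bibitem[BIKL]{BIKL} A. Bradford, A. Iribar L\'opez, A. Kretschmer, H. Larson, {\it The fifteenth cohomology group of moduli spaces of stable curves}, arXiv:2610.14377.

\bibitem[CLP]{CLP} S. Canning, H. Larson, S. Payne, {\it Extensions of tautological rings and motivic structures in the cohomology of $\Mb_{g,n}$}, arXiv:2307.08830.

\bibitem[CLPW]{CLPW} S. Canning, H. Larson, S. Payne, T. Willwacher, {\it FA-modules of holomorphic forms on $\Mb_{g,n}$}, arXiv:2509.08774.

\bibitem[Ga]{Ga} A. Gaifullin, {\it Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers, O. Randal-Williams, {\it $E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).

\bibitem[Ha1]{Ha1} J. Harer, {\it Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

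\bibitem[Ha2]{Ha2} J. Harer, {\it The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem[Lo]{Lo} E. Looijenga, {\it Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem[MW]{MW} I. Madsen, M. Weiss, {\it The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[MPPR]{MPPR} J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, {\it Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[Pa]{Pa} S. Payne, {\it On the Hodge and Tate conjectures for moduli spaces of curves}, arXiv:2605.20453.

\bibitem[Po]{Po} M. Polito, {\it The fourth tautological group of $\Mb_{g,n}$ and relations with the cohomology}, arXiv:math/0005129.

\bibitem[Sa]{Sa} M. Saito, {\it Mixed Hodge modules}, Publ. RIMS 26 (1990).

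\bibitem[To]{To} B. Totaro, {\it Configuration spaces of algebraic varieties}, Topology 35 (1996).

\bibitem[vZ]{vZ} J. van Zelm, {\it Nontautological bielliptic cycles}, Pacific J. Math. 294 (2018).

\end{thebibliography}

\end{document}
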